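\documentclass[a4paper, 12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\id}{\operatorname{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}

\title[Exactness and Banach-space structure]
{Exactness and the Banach-space structure of simple $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

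\begin{abstract}
Suppose that a separable $C^*$-algebra is isomorphic, as a Banach space, to a complemented
subspace of an exact $C^*$-algebra. We prove that each of its simple quotients that is
purely infinite or $\Zz$-stable is exact. So exactness is a Banach-space invariant of such
simple algebras, although it is not one for general $C^*$-algebras. It follows that the
full and reduced $C^*$-algebras of a countable linear group are isomorphic as Banach spaces
only when the group is amenable.
\end{abstract}

\maketitle

\section{Introduction}

The study of $C^*$-algebras as Banach spaces goes back to Kadison \cite{Kad}, who showed
that the isometric structure determines the Jordan structure. Much more is lost under
linear isomorphisms. Hamana showed that they preserve the property of being type~I
\cite{Ham}. On the other hand, Kirchberg proved that all separable nuclear $C^*$-algebras
not of type~I are isomorphic as Banach spaces \cite{Kir}, and Arias proved the same for the
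reduced $C^*$-algebras of the countable nonabelian free groups \cite{Ari}. Rosenthal
surveys the resulting classification problem in \cite{Ros}.

Beyond type~I, most methods for telling $C^*$-algebras apart as linear spaces apply only to
completely bounded maps. Exactness is the standard example. By work of Kirchberg and
Pisier, it is preserved by complete isomorphisms \cite{Pis}. Since $C^*_r(\FF_2)$ is exact
and $C^*(\FF_2)$ is not \cite{Was}, these two algebras are not completely isomorphic. But a
bounded map need not act on minimal tensor products, and the bounded and completely bounded
theories can differ sharply \cite{OikRos}. Even the results of Ricard and Roydor on almost
isometric maps \cite{RicRoy} rely on matrix norms. As far as we know, it has remained open
whether the Banach space of a $C^*$-algebra detects exactness, even for this pair of group
algebras.

In this paper we show that it does not in general (Example~\ref{eg:HT}), but that it does
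for separable simple $C^*$-algebras that are purely infinite or absorb the Jiang--Su
algebra $\Zz$ (Corollary~\ref{cor:invariant}). More generally, suppose that $A$ is
separable and is isomorphic to a complemented subspace of an exact $C^*$-algebra. We prove
that a simple quotient of $A$ is exact whenever the II$_1$ factors arising from its traces
have property~$\Gamma$ (Theorem~\ref{thm:main}). No assumption is made on the matrix norms
or the distortion of the isomorphism. We have not been able to remove the hypothesis on
traces, so the question for arbitrary simple $C^*$-algebras remains open.

The reason that simplicity helps is that a complemented embedding becomes almost
multiplicative, or almost antimultiplicative, after it is cut down near a generic pure
state. In a simple algebra, no representation can vanish on the small hereditary
subalgebras where this happens. Category arguments have also been used to analyse
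isomorphisms between commutative $C^*$-algebras; see \cite{Ple}.

\smallskip

Section~\ref{sec:prelim} collects the background that we need. In Section~\ref{sec:units}
we use the little Grothendieck inequality to show that a complemented embedding retains, on
average, a fixed part of either the product of matrix units or the opposite product
(Theorem~\ref{thm:average}).

In Section~\ref{sec:corners} we combine this with Baire's theorem to obtain norm estimates
on hereditary subalgebras (Theorem~\ref{thm:local}). One step adapts the standard argument
for maps that preserve zero products (compare \cite{ABEV}). Exactness plays no part in
these two sections.

Section~\ref{sec:main} contains the main theorem. There we average over matrix algebras to
produce completely contractive maps. Our use of property~$\Gamma$ is modelled on that of
Christensen, Pop, Sinclair and Smith \cite{CPSS}. In Section~\ref{sec:examples} we apply
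the theorem to group $C^*$-algebras and to $\Bb(\ell^2)$, and show that simplicity cannot
be dropped.

\section{Preliminaries and notation}\label{sec:prelim}

We write $\otimes$ for the minimal tensor product. We use the same symbol for a bounded
linear map and for its weak$^*$-continuous extension to the bidual. A \emph{retraction} of
a $C^*$-algebra $B$ onto a $C^*$-algebra $A$ is a pair of bounded linear maps
\[
T\colon A\to B\quad\text{and}\quad S\colon B\to A
\quad\text{with}\quad ST=\id_A\text{ and }\|T\|\le1.
\]
One exists precisely when $A$ is isomorphic, as a Banach space, to a complemented subspace
of $B$. We always write $\kappa:=\|S\|$. The opposite algebra $B^{\op}$ has the same Banach
space and involution as $B$, so $(T,S)$ is also a retraction of $B^{\op}$ onto $A$.

\subsection{Pure states}\label{sub:pure}

Let $\omega$ be a pure state of a separable $C^*$-algebra $A$, with GNS triple
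$(\pi,H,\Omega)$. Then $\pi$ maps a central summand of $A^{**}$ isomorphically onto
$\Bb(H)$. We use this to regard the rank-one operators
$\xi\eta^*=\langle\,\cdot\,,\eta\rangle\xi$ as elements of $A^{**}$. The projection
$p:=\Omega\Omega^*$ satisfies
\[
pxp=\omega(x)p\quad\text{and}\quad vpw^*=(\pi(v)\Omega)(\pi(w)\Omega)^*.
\]
Each unit vector $\xi\in H$ gives a pure state
$\omega_\xi=\langle\pi(\cdot)\xi,\xi\rangle$.

We recall a form of excision \cite{AAP}. Choose a positive contraction $a\in A$ with
$\omega(a)=1$, and a strictly positive contraction $d$ in
$\{x:\omega(x^*x)=\omega(xx^*)=0\}$. The range projection of $d$ is $1-p$, so the spectral
projection of $a(1-d)a$ at $1$ is $p$. Functional calculus now gives positive contractions
$h_n\in A$ that decrease to $p$ and satisfy $h_nh_{n+1}=h_{n+1}$. Let $r_n\in A^{**}$ be
the range projection of $h_n$, and put
\[
A_n:=\overline{h_nAh_n}\quad\text{and}\quad H_n:=\pi(r_n)H.
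\]
Then $A_n^{**}=r_nA^{**}r_n$, the $r_n$ decrease to $p$, and
\begin{equation}\label{eq:shrink}
\omega_{\xi_n}\to\omega\text{ weak$^*$ for every sequence of unit vectors }\xi_n\in H_n.
\end{equation}
Indeed, any cluster point takes the value $1$ at each $h_m$, and hence at $p$. We keep this
notation whenever a pure state $\omega$ is given.

\subsection{The little Grothendieck inequality}

Let $L$ be a linear contraction from $A$ to a Hilbert space. By the inequality of Pisier
and Haagerup \cite[Theorem~A.1]{Haa85}, there are states $f,g$ of $A$ such that
\begin{equation}\label{eq:GT}
\|L(x)\|^2\le f(x^*x)+g(xx^*).
\end{equation}
Kaplansky's density theorem extends this to $x\in A^{**}$. In particular $L$ carries
bounded strong$^*$ convergent sequences to norm convergent ones. If $(e_{ij})_{i,j\le N}$
are matrix units in $A^{**}$, then \eqref{eq:GT} and the Cauchy--Schwarz inequality give
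\begin{equation}\label{eq:small}
\frac1{N^2}\sum_{i,j}\|L(e_{ij})\|\le\sqrt{2/N}
\quad\text{and}\quad
\frac1N\sum_i\|L(e_{ii})\|\le\sqrt{2/N}.
\end{equation}

We let $B^{**}$ act on the Hilbert space $\Kk$ of the universal representation of $B$. Each
$\nu\in B^*$ has the form $\nu(b)=\langle b\zeta,\zeta'\rangle$ with $\|\zeta\|\le1$ and
$\|\zeta'\|\le\|\nu\|$. We then say that $(\zeta,\zeta')$ \emph{represents} $\nu$.

\subsection{Exactness and property \texorpdfstring{$\Gamma$}{Gamma}}

A $C^*$-algebra $B$ is \emph{exact} if $(B\otimes C)/(B\otimes J)=B\otimes(C/J)$ for every
ideal $J$ of a $C^*$-algebra $C$. It is enough to consider separable unital $C$. Exactness
passes to subalgebras and opposite algebras, and is determined by separable subalgebras.
Kirchberg proved that an exact $B$ is \emph{locally reflexive}: for each finite-dimensional
subspace $F\subseteq B^{**}$, the inclusion map is a point-weak$^*$ limit of complete
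contractions $F\to B$ (see \cite[Chapter~9]{BroOza}).

Let $N$ be a II$_1$ factor with separable predual and property~$\Gamma$. By \cite{Dix}
there are, for each $m$, projections $e^m_1,\dots,e^m_m$ in $N$ of trace $1/m$ and with sum
$1$ such that
\begin{equation}\label{eq:pinch}
P_m(a):=\sum_{l=1}^m e^m_l\,a\,e^m_l\to a\quad\text{weak$^*$ for every }a\in N.
\end{equation}
Property~$\Gamma$ is the negation of fullness \cite{Con}, and it passes to amplifications.

\section{Retractions and matrix units}\label{sec:units}

In this section we compare the products of $A$ and $B$ within one irreducible
representation. Fix a retraction $(T,S)$ of $B$ onto $A$, and a pure state of $A$ whose GNS
space $H$ contains an infinite orthonormal sequence $(e_i)$. Put
\[
e_{ij}:=e_ie_j^*\in A^{**}\quad\text{and}\quad
\nu_{ij}(b):=\langle\pi(S(b))e_j,e_i\rangle.
\]
Define linear contractions $T_j\colon A\to B$ by $T_j(x)=T(x)$ for odd $j$ and
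$T_j(x)=T(x^*)^*$ for even $j$. For $k,N\ge1$, let
\[
\alpha_{k,N}:=\frac1{N^{k+1}}\sum_{i_0,\dots,i_k=1}^N
\nu_{i_0i_k}\big(T_1(e_{i_0i_1})T_2(e_{i_1i_2})\cdots T_k(e_{i_{k-1}i_k})\big).
\]
Let $\alpha^{\op}_{k,N}$ be the same expression with the product taken in the opposite
algebra.

\begin{thm}\label{thm:average}
There is an odd $k\ge5$ for which $\limsup_N|\alpha_{k,N}|>0$ or
$\limsup_N|\alpha^{\op}_{k,N}|>0$.
\end{thm}
\begin{proof}
For a unit vector $\xi\in H$, let
\[
F_k(\xi):=\omega_\xi\big(S(T_1(\xi\xi^*)\cdots T_k(\xi\xi^*))\big).
\]
The contraction $w=T(\xi\xi^*)$ satisfies $\omega_\xi(S(w))=1$ and
$F_{2m+1}(\xi)=\omega_\xi(S(w(w^*w)^m))$. Choose $M$ with $t(1-t^4)^M\le1/(2\kappa)$ on
$[0,1]$, and write $1-(1-t^2)^M=\sum_{m\ge2}c_mt^m$. Then
$\|w-\sum_mc_mw(w^*w)^m\|\le1/(2\kappa)$, and so
\[
\operatorname{Re}\sum_mc_mF_{2m+1}(\xi)\ge\tfrac12\quad\text{for every unit vector }\xi.
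\]
Take $\xi_N=N^{-1/2}\sum_{i\le N}z_ie_i$, where the $z_i$ are independent and uniformly
distributed on $\TT$. The sum over $m$ is finite, so there is an odd $k\ge5$ such that
$\EE F_k(\xi_N)$ does not tend to $0$.

The expectation of $\prod_{j=0}^kz_{a_j}\overline{z_{b_j}}$ is $1$ if $b$ is a
rearrangement of $a$, and is $0$ otherwise. Only $O(N^k)$ tuples $a$ have a repeated entry.
Hence $\EE F_k(\xi_N)=\sum_\sigma G_\sigma+O(1/N)$, where $\sigma$ runs over the
permutations of $\{0,\dots,k\}$ and
\[
G_\sigma:=\frac1{N^{k+1}}\sum_{a_0,\dots,a_k=1}^N
\nu_{a_{\sigma(0)}a_0}\big(T_1(e_{a_1a_{\sigma(1)}})\cdots T_k(e_{a_ka_{\sigma(k)}})\big).
\]
Call $\sigma(j)$ and $\sigma^{-1}(j)$ the \emph{neighbours} of $j$. Let $(\zeta,\zeta')$
represent $\nu_{a_{\sigma(0)}a_0}$.

Suppose that $0$ is not a neighbour of $k$. Then $\zeta$ does not depend on the variables
$a_k$ and $a_{\sigma(k)}$, and each summand is at most
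$\kappa\|T_k(e_{a_ka_{\sigma(k)}})\zeta\|$ in modulus. We average over these one or two
variables first, and \eqref{eq:small} gives $|G_\sigma|\le\kappa\sqrt{2/N}$.

Suppose next that some $j\ge1$ has no neighbour smaller than $j$. Then neither $\zeta'$ nor
the product $b$ of the first $j-1$ factors depends on $a_j$ or $a_{\sigma(j)}$. Applying
\eqref{eq:small} to $x\mapsto\kappa^{-1}T_j(x^*)^*b^*\zeta'$ gives the same bound.

For any remaining $\sigma$, each $j\ge1$ has a smaller neighbour. So $\sigma$ is a single
cycle, and each set $\{0,\dots,j\}$ is an arc of this cycle. The neighbours of $0$ are $1$
and $k$. For $j<k$ the arc $\{0,\dots,j\}$ therefore has $0$ as one end, and by induction
it has $j$ as the other. Thus $\sigma$ is $j\mapsto j+1$ or $j\mapsto j-1$ modulo $k+1$. In
the first case $G_\sigma=\alpha_{k,N}$. In the second, put $i_j=a_{k-j}$; since
$T_j=T_{k+1-j}$, we get $G_\sigma=\alpha^{\op}_{k,N}$. So
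$\alpha_{k,N}+\alpha^{\op}_{k,N}$ does not tend to $0$.
\end{proof}

\section{Multiplicativity on hereditary subalgebras}\label{sec:corners}

We now pass from averages to norm estimates. Throughout this section $A$ and $B$ are
separable, $(T,S)$ is a retraction of $B$ onto $A$, and $I$ is a proper ideal of $A$ such
that $A/I$ has no nonzero finite-dimensional representation. Let $X$ be the Polish space of
pure states of $A$ that vanish on $I$.

It will be essential that the constant $\gamma$ below does not depend on $\eps$.

\begin{thm}\label{thm:local}
After replacing $B$ by $B^{\op}$ if necessary, there are $\omega\in X$, $k\ge5$ and
$\gamma>0$ with the following property. For each $\eps>0$ there are $n\ge1$, linear
contractions $R_1,\dots,R_k\colon A\to B$, and a linear map $R\colon B\to A$ with
$\|R\|\le\gamma$, such that
\begin{equation}\label{eq:local}
\big\|\pi\big(r_nR(R_1(y_1)\cdots R_k(y_k))r_n\big)-\pi(y_1\cdots y_k)\big\|\le\eps
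\end{equation}
for all contractions $y_1,\dots,y_k\in A_n^{**}$.
\end{thm}

We begin by choosing $\omega$. Let $\widetilde B=B+\CC1\subseteq B^{**}$. Call a map
$\Phi\colon\widetilde B\times A\to A$ \emph{basic} if
\begin{equation}\label{eq:basic}
\Phi(b,y)=u^*S\big(b\,T_j(vyw^*)\,c\big)u'
\end{equation}
for some $j$ and some contractions $u,u',v,w\in A$ and $c\in\widetilde B$. Given a basic
$\Phi$, a positive contraction $h\in A$ and $\lambda\in\CC$, define functions on $X$ by
\begin{align*}
\varphi_{\Phi,h}(\omega')
 &:=\sup_{\|b\|,\|y\|\le1}\Big(|\omega'(\Phi(b,hyh))|
   -\kappa\,\omega'\big((hyh)^*(hyh)\big)^{1/2}\Big),\\
\psi_{\Phi,h,\lambda}(\omega')
 &:=\sup_{\|y\|\le1}\big|\omega'\big(\Phi(1,hyh)-\lambda hyh\big)\big|.
\end{align*}
These functions are bounded and lower semicontinuous, so each is continuous at a comeagre
set of points. They depend continuously, in the supremum norm, on the parameters
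$u,u',v,w,c,h,\lambda$, and these range over a separable metric space. So by Baire's
theorem there is an $\omega\in X$ at which all of them are continuous, together with all
the corresponding functions for $B^{\op}$. We fix such an $\omega$ and use the notation of
Section~\ref{sub:pure}. Note that $\omega_\xi\in X$ for each unit vector $\xi\in H$.

Our first lemma moves the variable $y$ outside a basic map.

\begin{lemma}\label{lem:peel}
Let $\Phi$ be as in \eqref{eq:basic} and let $\delta>0$. Suppose that $f,g$ are states of
$A$ such that $g(vpv^*)<\delta^2$ and
\begin{equation}\label{eq:hyp}
\big|\omega\big(u^*S(bT_j(x)c)u'\big)\big|
 \le\kappa\big(f(x^*x)^{1/2}+g(xx^*)^{1/2}+\delta\big)
\end{equation}
for all contractions $b\in\widetilde B$ and $x\in A$. Then for all large $n$ we have
\[
\big\|\pi\big(r_n(\Phi(b,y)-\Phi(b,h_n)y)r_n\big)\big\|\le160\kappa\delta
\]
for all contractions $b\in\widetilde B$ and $y\in A_{n+1}$.
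\end{lemma}
\begin{proof}
Put $\beta=2\kappa\delta$. Let $y\in A_m$ be a contraction, and let $x=vyw^*$. Then
$g(xx^*)\le g(vr_mv^*)$. Writing $y=yp+y(r_m-p)$ gives
\[
f(x^*x)^{1/2}\le\omega(y^*y)^{1/2}+f\big(w(r_m-p)w^*\big)^{1/2}.
\]
Since $r_m$ decreases to $p$, we can fix $m$ with $\varphi_{\Phi,h_m}(\omega)<\beta$. By
continuity at $\omega$ and \eqref{eq:shrink}, for all large $n>m$ we have
$\varphi_{\Phi,h_m}(\omega_\xi)<\beta$ for every unit vector $\xi\in H_n$.

Fix such an $n$ and a contraction $b$, and define $L\colon A_n^{**}\to\Bb(H_n)$ by
$L(y)=\pi(r_n\Phi(b,y)r_n)$. Since $h_myh_m=y$ for $y\in A_n$, we have
\begin{equation}\label{eq:diag}
|\langle L(y)\xi,\xi\rangle|\le\beta\|y\|+\kappa\|\pi(y)\xi\|
\end{equation}
for $y\in A_n$ and unit vectors $\xi\in H_n$. Kaplansky's density theorem extends this to
$y\in A_n^{**}$.

We claim that for contractions $y\in A_n^{**}$ and unit vectors $\xi\in H_n$,
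\begin{equation}\label{eq:zero}
\pi(y)\xi=0\quad\text{implies}\quad\|L(y)\xi\|\le5\beta.
\end{equation}
Let $\eta\in H_n$ be a unit vector orthogonal to $\xi$. For $z\in\TT$, put
$y_z=y-zy\,\eta\xi^*$ and $\xi_z=\xi+z\eta$. Then $\pi(y_z)\xi_z=0$, $\|y_z\|\le2$ and
$\|\xi_z\|^2=2$. So \eqref{eq:diag} shows that the trigonometric polynomial
$z\mapsto\langle L(y_z)\xi_z,\xi_z\rangle$ is bounded by $4\beta$. Its coefficient of
$z^{-1}$ is $\langle L(y)\xi,\eta\rangle$. We also have
$|\langle L(y)\xi,\xi\rangle|\le\beta$, and the claim follows.

For a projection $e\in A_n^{**}$ we have
\[
L(e)-L(r_n)\pi(e)=L(e)\pi(r_n-e)-L(r_n-e)\pi(e),
\]
which has norm at most $10\beta$ by \eqref{eq:zero}. Each positive contraction lies in the
closed convex hull of the projections. Hence $\|L(x)-L(r_n)\pi(x)\|\le40\beta$ for every
contraction $x\in A_n^{**}$. If $y\in A_{n+1}$ is a contraction then $h_ny=y$. Taking $x=y$
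and $x=h_n$ therefore gives $\|L(y)-L(h_n)\pi(y)\|\le80\beta$.
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $\Phi$ be basic, let $\lambda=\omega(\Phi(1,p))$, and let $\delta>0$. Then for all
large $n$ we have $\|\pi(r_n\Phi(1,y)r_n)-\lambda\pi(y)\|\le2\delta$ for all contractions
$y\in A_n$.
\end{lemma}
\begin{proof}
The normal functional $\chi=\omega(\Phi(1,\cdot))-\lambda\omega$ vanishes on
$pA^{**}p=\CC p$. Since $r_m\to p$ strongly, we have $\|\chi(r_m\cdot r_m)\|\to0$. So
$\psi_{\Phi,h_m,\lambda}(\omega)<\delta$ for some $m$. By continuity at $\omega$ and
\eqref{eq:shrink}, for large $n$ all the operators in the statement have numerical radius
at most $\delta$. They therefore have norm at most $2\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Apply Theorem~\ref{thm:average} to $\omega$. Passing to $B^{\op}$ if necessary, we obtain
$k\ge5$ and $\alpha>0$ with $\limsup_N|\alpha_{k,N}|>2\alpha$. Fix
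$0<\delta<\alpha/\kappa$.

We first choose the indices. Given $(i_0,\dots,i_k)$, let $(\zeta,\zeta')$ represent
$\nu_{i_0i_k}$, and define
\[
\zeta_k:=\zeta\quad\text{and}\quad
\zeta_{j-1}:=T_j(e_{i_{j-1}i_j})\zeta_j\quad\text{for }j=k,\dots,1.
\]
For $2\le j\le k$, choose states $f_j,g_j$ that satisfy \eqref{eq:GT} for the map
$x\mapsto T_j(x)\zeta_j$ and depend only on $i_0,i_j,\dots,i_k$. At most $\delta^{-2}$
values of $i_{j-1}$ satisfy $g_j(e_{i_{j-1}i_{j-1}})\ge\delta^2$. So the tuples for which
this happens for some $j$ contribute at most $\kappa k/(N\delta^2)$ to $|\alpha_{k,N}|$.
Hence there is a tuple with
\[
|\langle\zeta_0,\zeta'\rangle|>2\alpha\quad\text{and}\quad
g_j(e_{i_{j-1}i_{j-1}})<\delta^2\text{ for }2\le j\le k.
\]

Kadison's transitivity theorem gives contractions $v_j\in A$ with
$\pi(v_j)\Omega=e_{i_j}$. Put
\[
R_j(y):=T_j(v_{j-1}yv_j^*)\quad\text{and}\quad S'(b):=v_0^*S(b)v_k.
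\]
Then $R_j(p)=T_j(e_{i_{j-1}i_j})$ and $\omega(S'(b))=\langle b\zeta,\zeta'\rangle$.

Next we construct contractions $c_k,\dots,c_1\in\widetilde B$ with
$\|c_j\zeta-\zeta_j\|<\delta$, starting from $c_k=1$. Suppose that $j\ge2$ and that $c_j$
has been chosen. The basic map $(b,y)\mapsto S'(bR_j(y)c_j)$ satisfies the hypotheses of
Lemma~\ref{lem:peel} with the states $f_j,g_j$. Moreover
$R_j(h_n)c_j\zeta\to R_j(p)c_j\zeta$ in norm by \eqref{eq:GT}, and
$\|R_j(p)c_j\zeta-\zeta_{j-1}\|<\delta$. So for a large enough $n_j$, the element
$c_{j-1}:=R_j(h_{n_j})c_j$ satisfies $\|c_{j-1}\zeta-\zeta_{j-1}\|<\delta$ and
\begin{equation}\label{eq:step}
\big\|\pi\big(r_n\big(S'(bR_j(y)c_j)-S'(bc_{j-1})y\big)r_n\big)\big\|\le160\kappa\delta
\end{equation}
for all $n>n_j$ and all contractions $b\in\widetilde B$ and $y\in A_n$.

Finally apply Lemma~\ref{lem:scalar} to $(b,y)\mapsto S'(bR_1(y)c_1)$. Here
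$\lambda=\langle R_1(p)c_1\zeta,\zeta'\rangle$, so
$|\lambda|\ge2\alpha-\kappa\delta\ge\alpha$. Fix an $n$ that exceeds every $n_j$ and for
which the conclusion of that lemma holds. Let $y_1,\dots,y_k\in A_n$ be contractions. Using
$y_j=r_ny_jr_n$, we apply \eqref{eq:step} for $j=k,\dots,2$ in turn, and then
Lemma~\ref{lem:scalar}, to get
\[
\big\|\pi\big(r_nS'(R_1(y_1)\cdots R_k(y_k))r_n\big)-\lambda\pi(y_1\cdots y_k)\big\|
\le(160k\kappa+2)\delta.
\]
By separate weak$^*$ continuity, this also holds for contractions in $A_n^{**}$. Now take
$R=\lambda^{-1}S'$ and $\gamma=\kappa/\alpha$, and choose $\delta$ so that
$(160k\kappa+2)\delta\le\alpha\eps$.
\end{proof}

By giving up the two outer variables, we can replace $R$ with a completely bounded map.

\begin{cor}\label{cor:VW}
In the situation of Theorem~\ref{thm:local}, there are operators $V,W\colon H\to\Kk$ with
$\|V\|\le\gamma$ and $\|W\|\le1$ such that
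\[
\|V^*R_2(x)R_3(y)R_4(z)W-\pi(xyz)\|\le\eps
\]
for all contractions $x,y,z\in A_n$.
\end{cor}
\begin{proof}
Let $(\zeta,\zeta')$ represent $\omega\circ R$. Let $V$ and $W$ vanish on $H_n^\perp$, and
for $\xi,\eta\in H_n$ put
\[
V\eta:=R_1(\Omega\eta^*)^*\zeta'\quad\text{and}\quad
W\xi:=R_5(r_n)\cdots R_{k-1}(r_n)\,R_k(\xi\Omega^*)\zeta.
\]
(When $k=5$ the second formula reads $W\xi=R_5(\xi\Omega^*)\zeta$.) Apply \eqref{eq:local}
to the tuple $(\Omega\eta^*,x,y,z,r_n,\dots,r_n,\xi\Omega^*)$, and take the matrix
coefficient at $\Omega$. The result follows because
$\omega\big((\Omega\eta^*)xyz(\xi\Omega^*)\big)=\langle\pi(xyz)\xi,\eta\rangle$.
\end{proof}

\section{Simple quotients and their exactness}\label{sec:main}

We come now to the main theorem. Its hypothesis concerns only tracial representations.

\begin{defn}
A $C^*$-algebra $Q$ has \emph{no full traces} if every II$_1$ factor generated by a
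representation of a hereditary subalgebra of $Q$ has property~$\Gamma$.
\end{defn}

\begin{thm}\label{thm:main}
Let $A$ be a separable $C^*$-algebra that is isomorphic, as a Banach space, to a
complemented subspace of an exact $C^*$-algebra. Then every simple quotient of $A$ with no
full traces is exact.
\end{thm}

\begin{rmk}\label{rmk:classes}
A purely infinite simple $C^*$-algebra has no full traces, because its hereditary
subalgebras have no tracial states. A separable $\Zz$-stable $C^*$-algebra also has no full
traces. Its hereditary subalgebras are $\Zz$-stable \cite[Corollary~3.1]{TomWin}, so each
II$_1$ factor that they generate has the hyperfinite II$_1$ factor as a tensor factor.
\end{rmk}

The maps $R_j$ of the preceding section need not be completely bounded. We correct this
with two averaging lemmas. A map is \emph{$m$-contractive} if its amplification to
$m\times m$ matrices is contractive.

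\begin{lemma}\label{lem:matrix}
Let $U\colon N\to D$ be a linear contraction between von Neumann algebras, and let
$(e_{ij})_{i,j\le m}$ be matrix units in $N$. Then the map
\[
\widehat U\colon e_{11}Ne_{11}\to M_m(D),\qquad
\widehat U(a):=\tfrac1m\big[U(e_{i1}ae_{1j})\big]_{i,j},
\]
is $m$-contractive.
\end{lemma}
\begin{proof}
Identify each $u$ in the unitary group $\mathrm U(m)$ with $\sum_{i,s}u_{is}e_{is}$. Given
a contraction $[a_{st}]\in M_m(e_{11}Ne_{11})$, let $a=\sum_{s,t}e_{s1}a_{st}e_{1t}$. The
kernel
\[
U(uav^*)=\sum_{i,j,s,t}u_{is}\overline{v_{jt}}\,U(e_{i1}a_{st}e_{1j})
\]
is bounded by $1$ on $\mathrm U(m)\times\mathrm U(m)$. So the associated integral operator,
with respect to normalised Haar measure, is a contraction. The functions
$u\mapsto\sqrt m\,u_{is}$ are orthonormal. The matrix of the integral operator with respect
to them has entries $\frac1mU(e_{i1}a_{st}e_{1j})$, and so equals
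$[\widehat U(a_{st})]_{s,t}$.
\end{proof}

\begin{lemma}\label{lem:theta}
Let $N\subseteq\Bb(\Ll)$ be a factor with separable predual, not necessarily containing
$1_{\Ll}$. Suppose that $N$ is properly infinite, or is of type II$_1$ with
property~$\Gamma$. Let $U_1,U_2,U_3$ be linear contractions from $N$ to a von Neumann
algebra $D$, and let $\Psi\colon D\to\Bb(\Ll)$ be a weak$^*$-continuous linear map such
that
\[
\|\Psi(U_1(x)U_2(y)U_3(z))-xyz\|\le\eps\quad\text{for all contractions }x,y,z\in N.
\]
Then there is a complete contraction $\theta\colon N\to D$ such that
$\|\Psi(\theta(a))-a\|\le\eps\|a\|$ for all $a\in N$.
\end{lemma}
\begin{proof}
Suppose first that $N$ is properly infinite. Choose isometries $s_1,\dots,s_m\in N$ with
orthogonal ranges, let $e_{ij}=s_is_j^*$, and define
\[
\theta_m(a):=\frac1{m^2}\sum_{i,j}U_1(s_i^*)U_2(s_ias_j^*)U_3(s_j)
=Y\,\widehat U_2(s_1as_1^*)\,Z.
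\]
Here the row $Y=m^{-1/2}(U_1(s_i^*))_i$ and the column $Z=m^{-1/2}(U_3(s_j))_j$ are
contractions. So $\theta_m$ is $m$-contractive by Lemma~\ref{lem:matrix}, and the
hypothesis gives $\|\Psi(\theta_m(a))-a\|\le\eps\|a\|$.

Now suppose that $N$ has property~$\Gamma$. Extend the projections $e^m_l$ of
\eqref{eq:pinch} to matrix units $(e_{ij})$, and define
\[
\theta_m(a):=\iint U_1(u^*)\,U_2(uP_m(a)v^*)\,U_3(v)\,du\,dv,
\]
where the integrals are over $\mathrm U(m)$. Then
$\|\Psi(\theta_m(a))-P_m(a)\|\le\eps\|a\|$. The orthogonality relations give
\[
\theta_m(a)=\frac1{m^2}\sum_{l,i,j}U_1(e_{li})U_2(e_{il}ae_{lj})U_3(e_{jl})
=\sum_lY_l\,\widehat U_2(e_{1l}ae_{l1})\,Z_l,
\]
with rows $Y_l=m^{-1/2}(U_1(e_{li}))_i$ and columns $Z_l=m^{-1/2}(U_3(e_{jl}))_j$. They
also give $\sum_lY_lY_l^*=\int U_1(u)U_1(u)^*\,du\le1$, and likewise
$\sum_lZ_l^*Z_l\le1$. So again $\theta_m$ is $m$-contractive.

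In either case, any point-weak$^*$ cluster point $\theta$ of $(\theta_m)$ has the required
properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q=A/I$ be simple with no full traces. We may assume that $Q$ is infinite dimensional.
Let $(T,S)$ be a retraction of an exact $C^*$-algebra $B$ onto $A$. Replacing $B$ by
$C^*(T(A))$, and then by its opposite if necessary, we obtain $\omega$ and $\gamma$ from
Theorem~\ref{thm:local}. Since $Q$ is simple, we can identify it with
$\pi(A)\subseteq\Bb(H)$.

Let $J$ be an ideal of a separable unital $C^*$-algebra $C$, and let $\rho$ be an
irreducible representation of $Q\otimes C$ on $\Ll$ that vanishes on $Q\otimes J$. Write
$\dot c$ for the class of $c$ in $C/J$. Fix a finite sum
$x=\sum_la_l\otimes c_l\in Q\otimes C$, and let $\dot x=\sum_la_l\otimes\dot c_l$. We will
show that
\begin{equation}\label{eq:goal}
\|\rho(x)\|\le\gamma\|\dot x\|.
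\end{equation}
It then follows by continuity that every such $\rho$ vanishes on the kernel of
$Q\otimes C\to Q\otimes(C/J)$. So this kernel is $Q\otimes J$, and $Q$ is exact.

Write $\rho(a\otimes c)=\rho_Q(a)\rho_C(c)$ for commuting nondegenerate representations
$\rho_Q$ and $\rho_C$. Then $\rho_C(J)=0$, and $M:=\rho_Q(Q)''$ is a factor on the
separable space $\Ll$. If $M$ is of type~I, then $M$ and $M'$ generate their spatial tensor
product, so $\|\rho(x)\|\le\|\dot x\|$. As we may assume that $\gamma\ge1$, this gives
\eqref{eq:goal}. So suppose that $M$ is not of type~I.

Extend $\rho$ to $(Q+\CC1_H)\otimes C$, and then use Arveson's theorem to extend it to a
unital completely positive map $\tilde\rho$ on $\Bb(H)\otimes C$. Since $1\otimes C$ lies
in the multiplicative domain, $\tilde\rho(d\otimes c)=\Lambda(d)\rho_C(c)$ for a unital
completely positive map $\Lambda$ that extends $\rho_Q$.

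Fix $\eps>0$, and take $n$, the $R_j$, $V$ and $W$ from Corollary~\ref{cor:VW}. Let
$\Psi\colon B^{**}\to\Bb(\Ll)$ be the weak$^*$-continuous extension of the map
$b\mapsto\Lambda(V^*bW)$ on $B$. The map
\[
b\otimes c\mapsto\tilde\rho(V^*bW\otimes c)=\Psi(b)\rho_C(c)
\]
has norm at most $\gamma$ on $B\otimes C$, and it vanishes on $B\otimes J$. Since $B$ is
exact, we obtain
\begin{equation}\label{eq:minbound}
\Big\|\sum_l\Psi(b_l)\rho_C(c_l)\Big\|\le\gamma\Big\|\sum_lb_l\otimes\dot c_l\Big\|
\end{equation}
for $b_l\in B$. Local reflexivity of $B$ extends \eqref{eq:minbound} to $b_l\in B^{**}$.

Let $\sigma\colon A^{**}\to M$ be the normal extension of $\rho_Q\circ\pi$, and put
$r=\sigma(r_n)$. Since $Q$ is simple, $\rho_Q$ is faithful, and so $r\ne0$. The map
$\sigma$ restricts to an isomorphism on a central summand of $A^{**}$. Let $\iota$ be the
inverse of this isomorphism, so that $\iota(rMr)\subseteq A_n^{**}$. We apply $\Lambda$ to
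the estimate of Corollary~\ref{cor:VW}, and extend the result to $A_n^{**}$ by separate
weak$^*$ continuity. This shows that the maps $U_j=R_{j+1}\circ\iota$ on $N=rMr$ satisfy
the estimate in the hypothesis of Lemma~\ref{lem:theta}.

If $r$ is infinite, then $N$ is properly infinite. Otherwise $N$ is a II$_1$ factor
generated by a representation of the hereditary subalgebra $\pi(A_n)$ of $Q$, and so it has
property~$\Gamma$. In both cases Lemma~\ref{lem:theta} gives a complete contraction
$\theta\colon rMr\to B^{**}$ with $\|\Psi(\theta(a))-a\|\le\eps\|a\|$.

Let $e\in M$ be a projection with $e=s^*s$ and $ss^*\le r$ for some $s\in M$. The map
$a\mapsto\theta(s\rho_Q(a)s^*)$ is completely contractive on $Q$. So \eqref{eq:minbound}
with $b_l=\theta(s\rho_Q(a_l)s^*)$ gives
\begin{equation}\label{eq:corner}
\|e\rho(x)e\|=\Big\|\sum_ls\rho_Q(a_l)s^*\rho_C(c_l)\Big\|
\le\gamma\|\dot x\|+\eps\sum_l\|a_l\|\|c_l\|.
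\end{equation}

We claim that \eqref{eq:corner} also holds for $e=1$. This is immediate if $r$ is infinite,
since then $r$ is equivalent to $1$. If $r$ is finite, let $f\in M$ be any nonzero finite
projection. Then $fMf$ is an amplification of $rMr$, so it has property~$\Gamma$. Choose
projections $e^m_i\in fMf$ as in \eqref{eq:pinch}. For large $m$ they are all subequivalent
to $r$, so the norm of $\sum_ie^m_i\rho(x)e^m_i$ is at most the right-hand side of
\eqref{eq:corner}. These operators converge weakly to $f\rho(x)f$. Letting $f$ increase to
$1$ proves the claim.

Neither $x$ nor $\gamma$ depends on $\eps$, so letting $\eps\to0$ gives \eqref{eq:goal}.
\end{proof}

\begin{cor}\label{cor:invariant}
Let $A$ and $B$ be separable simple $C^*$-algebras, each of which is purely infinite or
$\Zz$-stable. If $A$ and $B$ are isomorphic as Banach spaces, then $A$ is exact if and only
if $B$ is exact.
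\end{cor}
\begin{proof}
By Remark~\ref{rmk:classes}, Theorem~\ref{thm:main} applies to both algebras.
\end{proof}

In the purely infinite case we can dispense with separability.

\begin{cor}\label{cor:nonsep}
Let $A$ be any $C^*$-algebra that is isomorphic to a complemented subspace of an exact
$C^*$-algebra. Then every unital purely infinite simple quotient of $A$ is exact.
\end{cor}
\begin{proof}
Let $q\colon A\to Q$ be such a quotient, and let $(T,S)$ be a retraction of an exact
algebra onto $A$. Fix a separable subalgebra $Q_0\subseteq Q$. Every separable subalgebra
of $Q$ lies in a separable purely infinite simple subalgebra containing $1_Q$ (see
\cite[II.8.5]{Bla}). So there are separable subalgebras
$D_1\subseteq D_2\subseteq\cdots$ of $A$ such that each $q(D_m)$ is purely infinite simple
and contains $Q_0$ and $1_Q$, and such that $S(C^*(T(D_m)))\subseteq D_{m+1}$. Let $D$ be
the closure of their union. Then $(T,S)$ restricts to a retraction of $C^*(T(D))$ onto $D$,
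and $q(D)$ is purely infinite simple. By Theorem~\ref{thm:main}, $q(D)$ is exact, and hence
so is $Q_0$.
\end{proof}

\begin{rmk}
The hypothesis on traces is used only when the projection $r$ is finite. We do not know
whether Theorem~\ref{thm:main} holds without it. For an arbitrary separable simple $A$, the
theorem does show that $A$ is exact if and only if $A\otimes\Zz$ is isomorphic to a
complemented subspace of an exact $C^*$-algebra.
\end{rmk}

\section{Examples}\label{sec:examples}

We finish with two applications and a counterexample.

\begin{eg}\label{eg:calkin}
The Calkin algebra is unital, purely infinite and simple. It contains $C^*(\FF_2)$, so it
is not exact. By Corollary~\ref{cor:nonsep}, neither $\Bb(\ell^2)$ nor the Calkin algebra
is isomorphic to a complemented subspace of an exact $C^*$-algebra.
\end{eg}

\begin{eg}\label{eg:groups}
Choose a separable unital purely infinite simple subalgebra of the Calkin algebra that
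contains $C^*(\FF_2)$. It is a non-exact quotient of $C^*(\FF_\infty)$. So by
Theorem~\ref{thm:main}, $C^*(\FF_\infty)$ is not isomorphic to a complemented subspace of
an exact $C^*$-algebra. If a discrete group $G$ contains $\FF_2$, then it contains
$\FF_\infty$, and there is a conditional expectation of $C^*(G)$ onto $C^*(\FF_\infty)$. So
the same conclusion holds for $C^*(G)$. In particular, $C^*(\FF_2)$ and $C^*_r(\FF_2)$ are
not isomorphic as Banach spaces.

Now let $G$ be a countable linear group. Then $C^*_r(G)$ is exact \cite{GHW}, and $G$
contains $\FF_2$ unless it is amenable \cite{Tits}. So $C^*(G)$ and $C^*_r(G)$ are
isomorphic as Banach spaces if and only if $G$ is amenable.
\end{eg}

The last example only combines known theorems, and it may be familiar to specialists.

\begin{eg}\label{eg:HT}
Let $I=\bigoplus_nM_n(\CC)$. Haagerup and Thorbj{\o}rnsen \cite{HaaTho} constructed a
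unital embedding of $C^*_r(\FF_2)$ in $\prod_nM_n(\CC)/I$. Its preimage $D$ is a separable
extension
\[
0\to I\to D\to C^*_r(\FF_2)\to0.
\]
The quotient has the metric approximation property \cite{Haa79}. A quotient map onto a
separable $C^*$-algebra with this property has a contractive linear right inverse
\cite{And, ChoEff}. So $D$ is isomorphic, as a Banach space, to the exact $C^*$-algebra
$I\oplus C^*_r(\FF_2)$.

Suppose that $D$ were exact. Then it would be locally reflexive, so the operator system
spanned by the two generators would have a unital completely positive lifting to $D$
\cite[Proposition~9.1.4]{BroOza}. Extend this lifting to a unital completely positive map
$\Bb(\ell^2(\FF_2))\to\prod_nM_n(\CC)$, and compose with the quotient by $I$. The
generators are sent to unitaries, so they lie in the multiplicative domain. Composing
further with a tracial state of $\prod_nM_n(\CC)/I$ gives an invariant mean on
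$\ell^\infty(\FF_2)$, which is impossible. So $D$ is not exact.

Traces are not the cause of this failure. The algebra $C^*_r(\FF_2)$ has the completely
contractive approximation property \cite{DeCHaa}, so $C^*_r(\FF_2)\otimes\Oo_2$ has the
metric approximation property. Hence the non-exact $\Oo_2$-stable algebra $D\otimes\Oo_2$
is isomorphic, as a Banach space, to the exact algebra
$(I\oplus C^*_r(\FF_2))\otimes\Oo_2$. Thus simplicity cannot be dropped from
Corollary~\ref{cor:invariant}.
\end{eg}

\end{document}
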